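\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\newcommand{\qp}{\mathbf{Q}_p}
\newcommand{\zp}{\mathbf{Z}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\fp}{\mathbf{F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cas}{\mathfrak{c}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\an}{{\rm an}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Irreducible $p$-adic Banach representations\\ without infinitesimal character}
\author{Claude}
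\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By studying bounded solutions of the Casimir equation, we disprove the conjecture of Dospinescu and Schraen on the existence of infinitesimal characters. It fails for $\GL_n(\qp)$, $n\geq 2$, and, when $p$ is odd, for every non-commutative reductive group with the possible exception of those built from the quasi-split ${\rm SU}_3$. For groups that are not quasi-split, it fails for unitary representations.
\end{abstract}

\section{Introduction}

We show that the centre of the enveloping algebra need not act by scalars on the locally analytic vectors of an absolutely irreducible admissible Banach representation of a $p$-adic reductive group. These vectors need not even form a representation of finite length.

\subsection{Notation}\label{not}

Let $L$ be a finite extension of $\qp$, with integers $\OO$, uniformiser $\varpi$ and residue field $k$. We enlarge $L$ freely. A bar denotes reduction modulo $\varpi$, except in $\bar k$ and for opposite unipotent radicals, and $^\vee$ denotes the Pontryagin dual.

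A \emph{representation} of a $p$-adic Lie group $H$ is, unless otherwise stated, an admissible Banach representation over $L$. Subrepresentations are closed. If $K\subset H$ is compact open, the dual $\Pi^*$ of a representation is finitely generated over $\OO[[K]][1/p]$. By \cite{ST1,ST2}, representations form an abelian category with the descending chain condition, the functor $\Pi\mapsto\Pi^\an$ of locally analytic vectors is exact and faithful, and
$$(\Pi^\an)^*=D(K)\otimes_{\OO[[K]]}\Pi^*,$$
where $D(K)$ is the distribution algebra.

By \cite{DS}, every endomorphism of an irreducible admissible Banach or locally analytic representation is algebraic over $L$. In the Banach case the endomorphism algebra is finite dimensional, and it equals $L$ exactly when the representation is absolutely irreducible. So a non-zero representation has an absolutely irreducible subrepresentation, after enlarging $L$.

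Our Lie algebras $\hh={\rm Lie}(H)$ are reductive, and are always viewed over $\qp$. We fix a non-degenerate invariant symmetric bilinear form on $\hh$. Its Casimir element is $\cas=\sum_a X_aX^a$, for dual bases $(X_a)$ and $(X^a)$. We call $\Pi$ \emph{scalar} if $\cas$ acts on $\Pi^\an$ by an element of $L$, and \emph{transcendental} if no non-zero polynomial in $\cas$ kills $\Pi^\an$. A representation that is not scalar has no infinitesimal character.

\subsection{The conjecture of Dospinescu and Schraen}

Let $G$ be a connected reductive group over $\qp$. Dospinescu and Schraen \cite{DS} conjectured that $\Pi^\an$ has an infinitesimal character whenever $\Pi$ is an absolutely irreducible representation of $G(\qp)$. They proved it when $\Pi^\an$ is itself absolutely irreducible. In the introduction of \cite{DPS1} the problem is recorded as open for every $G$ other than a torus, along with the question whether $\Pi^\an$ has finite length.

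The conjecture holds for the \emph{unitary} representations of $\GL_2(\qp)$ \cite{D1,CDP}. The formula behind this result is the starting point of \cite{D2}, where it reduces the computation of the Jacquet module of $\Pi^\an$ to a differential equation. Many Hecke eigenspaces in completed cohomology also have an infinitesimal character \cite{DPS1}. Its existence is the hypothesis of the bounds for the Gelfand--Kirillov dimension in \cite{DPS2,Sor,Zh}, and of the finite length theorem of \cite{PD}.

\begin{theorem}\label{th1}
Suppose that one of the following holds.

a) $G$ is not quasi-split.

b) $G$ has a Levi subgroup, possibly $G$ itself, whose adjoint group has a factor $\Res_{F/\qp}\PGL_2$, where $F=\qp$ if $p=2$.

\noindent Then, for $L$ large enough, $G(\qp)$ has an absolutely irreducible admissible Banach representation which is not scalar, and so has no infinitesimal character. In case a) it can be chosen unitary.
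\end{theorem}

The theorem covers every split group that is not a torus, for all $p$. For $p$ odd it covers $\GL_n(F)$ for all $n\geq 2$ and all $F$. In fact it then covers every non-commutative $G$, unless all simple factors of $G^{\rm ad}$ are restrictions of scalars of quasi-split unitary groups in three variables. Indeed, an irreducible relative root system has at most one multipliable simple root.

\subsection{Locally analytic vectors of infinite length}

One might hope that the centre at least acts through a finite dimensional quotient. This is false as well.

\begin{theorem}\label{th2}
Let $D$ be the quaternion division algebra over $\qp$, and let $E\subset D$ be an unramified quadratic extension.

1) Let $\chi:E^*/\qp^*\to L^*$ be a continuous character whose derivative is not a weight of any finite dimensional representation of ${\rm Lie}(D^*/\qp^*)$. Then every non-zero subrepresentation of the continuous induction $\Ind_{E^*/\qp^*}^{D^*/\qp^*}\chi$ is transcendental.

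2) Suppose that $\PGL_1(D)$ is a factor of the adjoint group of a minimal Levi subgroup of $G$. Then $G(\qp)$ has an absolutely irreducible admissible unitary representation $\Pi$ which is transcendental. The representation $\Pi^\an$ has infinite length.
\end{theorem}

Part 2) applies to $D^*$, to $\GL_m(D)$, and to the non-split forms of ${\rm SO}_{2m+1}$ and ${\rm Sp}_{2m}$ over $\qp$.

\subsection{Tensor products and differential equations}

Let $\Pi$ be scalar and let $V$ be an algebraic representation. The space $\Pi^\an\otimes V$ breaks up under $\cas$. This gives the translation functors studied in \cite{JLS} and, for $\GL_2(\qp)$, in \cite{Di}. But $\cas$ is unbounded, and a piece of $\Pi^\an\otimes V$ comes from a piece of $\Pi\otimes V$ only if a first order differential system has bounded solutions. Theorem \ref{th1} rests on showing that often there are none. Here is the simplest case.

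\begin{theorem}\label{th3}
Let $\rho$ be an absolutely irreducible two dimensional $L$-representation of ${\rm Gal}(\overline{\mathbf Q}_p/\qp)$, with Hodge--Tate--Sen weights $a,b\in L$ such that $a-b\notin\Z$. Let $\Pi(\rho)$ be the corresponding representation of $\GL_2(\qp)$. Then $\Pi(\rho)\otimes L^2$ has finite length, and none of its non-zero quotients is scalar.
\end{theorem}

The proof uses $(\varphi,\Gamma)$-modules, in the spirit of \cite{D2} and of Colmez's use of the operator $\nabla/t$ in \cite{C2}.

For other groups we read the differential system modulo $p$. The idea of computing the symbol of $\cas$ at radii tending to $1$, on a graded module that does not depend on the radius, comes from Sorgdrager \cite{Sor}. It builds on \cite{ST2,AW}. We apply it to a tensor product, with weights chosen so that each layer of the Lie algebra dominates at some radius. All Frobenius twists of the symbol then appear. As a result, a bounded solution forces a \emph{rational} element of the Lie algebra to act non-injectively modulo $p$ (Proposition \ref{key}). This cannot happen for a division algebra. For $\PGL_2(F)$ with $F\neq\qp$, it would make a supersingular representation finitely presented, contrary to the theorem of Schraen and Wu \cite{Sc,Wu}. Parabolic induction then gives the general case.

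\section{The symbol of the Casimir operator}

\subsection{Filtrations on Iwasawa modules}\label{filt}

Let $X_1,\dots,X_m$ be a basis of $\hh$, and let $\omega_1,\dots,\omega_m\in[1,p)$ be rational numbers. Multiply all the $X_a$ by a common large power of $p$. The lattice $\mathscr L$ they span then satisfies $[\mathscr L,\mathscr L]\subset p^{4p}\mathscr L$, and $K=\exp\mathscr L$ is a uniform open subgroup of $H$, as small as we wish. Put $g_a=\exp X_a$, $b_a=g_a-1$ and $\Lambda=\OO[[K]]$. For $r<1$ close to $1$, set
$$\Big\|\sum_\alpha c_\alpha b^\alpha\Big\|_r=\max_\alpha|c_\alpha|\,r^{\omega_1\alpha_1+\dots+\omega_m\alpha_m}.$$
The numbers $2\omega_a$ are the values of a $p$-valuation on the ordered basis $(g_a)$, so this norm is submultiplicative \cite[Prop.~4.2]{ST2}. The algebra $D(K)$ maps to the completion of $\Lambda[1/p]$, and there $X_a=\log(1+b_a)$.

Commutators in $K$ are $p^{4p}$-th powers. Hence
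$$\|b_ab_{a'}-b_{a'}b_a\|_r\leq\max(|p|,r^{p^{4p}})<r^{\omega_a+\omega_{a'}}$$
for $r$ close to $1$. The graded ring of $\Lambda[1/p]$ is therefore $A[\varepsilon^{\pm1}]$, where $A=k[b_1,\dots,b_m]$ and $\varepsilon$ is the symbol of $\varpi$.

In the same way $\overline\Lambda=k[[K]]$, filtered by $\deg b_a=\omega_a$, has graded ring $A$. For a finitely generated $\overline\Lambda$-module $Y$, let $\Ch(Y)\subset\bar k^m$ be the support of $\gr Y$, for any good filtration. In a short exact sequence, $\Ch$ of the middle term is the union of the other two. Moreover $\Ch(Y)\subset\{0\}$ if and only if $Y$ is finite dimensional.

Let $\mathscr F$ be a finite free $\Lambda$-module with a basis $(e_j)$. We give it the maximum norm, and write $\mathscr F_r$ for the completion of $\mathscr F[1/p]$.

\begin{lemma}\label{grob}
Let $N\subset\mathscr F$ be a submodule such that $\mathscr F/N$ is $\OO$-flat. For all $r$ close enough to $1$, the symbol of any non-zero element of the closure of $N[1/p]$ in $\mathscr F_r$ lies in $(\gr\overline N)[\varepsilon^{\pm1}]$.
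\end{lemma}

\begin{proof}
It suffices to treat an element $x\in N$. Choose finitely many $f_i\in N$ such that the symbols of the $\overline{f_i}$ generate $\gr\overline N$. Terms divisible by $\varpi$ have norm at most $|\varpi|$. So for $r$ close to $1$, the symbol of $f_i$ is that of $\overline{f_i}$.

Choose a set $\Sigma$ of monomials $b^\alpha e_j$ spanning a complement of $\gr\overline N$ in $\gr\overline{\mathscr F}$. Cancel the symbol of $x$ by subtracting an $\OO$-linear combination of the $b^\beta f_i$ and of monomials in $\Sigma$, all terms having norm $\|x\|_r$. Repeat with the remainder. The norms of elements of $\mathscr F$ accumulate only at $0$, so the process converges. It gives $x=x'+x''$, where $x'\in N$ and $x''$ is a series in the monomials of $\Sigma$.

Thus $x''\in N$. Suppose $x''\neq0$, and divide it by the largest possible power of $\varpi$. By flatness the result still lies in $N$. The symbol of its reduction is then a non-zero element of $\gr\overline N$ in the span of $\Sigma$, which is absurd. So $x''=0$. In particular no monomial of $\Sigma$ was used in the first step, which is the assertion.
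\end{proof}

\subsection{Scalar subrepresentations of a tensor product}\label{tens}

Let $V$ be a finite dimensional representation of $H$ such that $\hh\to{\rm End}(V)$ is injective. Let $V^0\subset V$ be any lattice. For $X\in\hh-\{0\}$, let $\|X\|$ be the operator norm on $V^0$. Let $\overline X\in{\rm End}(\overline V)$ be the reduction of $\lambda^{-1}X$, where $|\lambda|=\|X\|$. It is non-zero and well defined up to a scalar.

Let $e$ be the ramification index of $L$. Choose a basis $(X^a)$ of the $\qp$-vector space $\hh$ that is orthogonal for this norm. We may scale it so that
$$\|X^a\|=Cp^{t_a},\qquad t_a\in[0,1)\cap e^{-1}\Z,$$
for some constant $C$. A \emph{layer} is the set of indices $a$ with a given value of $t_a$. We use the same $\lambda$ for all $X^a$ in one layer.

Choose a strictly increasing, strictly convex function $\omega:e^{-1}\Z\to\mathbf Q_{>0}$ with $\omega(0)=1$ and $\omega(t+1)=p\,\omega(t)$. A good rational approximation of $p^t$ will do. Apply \S\ref{filt} to the basis $(X_a)$ dual to $(X^a)$, with $\omega_a=\omega(t_a)$. Rescaling this basis changes only $C$. We take $K$ so small that it preserves $V^0$ and acts trivially on $\overline V$.

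To each $y\in\bar k^m-\{0\}$ we attach an element $X_y\in\hh-\{0\}$, as follows. Choose a layer on which $y$ does not vanish. Let $U$ be the span of the vectors $(y_a^{p^j})_a$ for $j\geq j_0$, where $a$ runs over this layer. Frobenius maps $U$ into itself, hence onto itself. So $U$ does not depend on $j_0$ and is defined over $\fp$. Choose a non-zero $\fp$-rational vector $(u_a)\in U$, and put $X_y=\sum\tilde u_aX^a$ with lifts $\tilde u_a\in\zp$. By orthogonality, $\overline{X_y}=\sum u_a\overline{X^a}$.

\begin{proposition}\label{key}
Let $\Pi$ be a representation of $K$, with a $K$-stable unit ball $\Pi^0$ whose reduction is $\pi$. Let $\Pi'\subset\Pi\otimes V$ be a subrepresentation, and let $S\subset\pi\otimes\overline V$ be the reduction of $\Pi'\cap(\Pi^0\otimes V^0)$. Suppose that $\Pi$ and $\Pi'$ are both scalar. Let $y\in\bar k^m-\{0\}$.

1) If $y\in\Ch(S^\vee)$, then $\overline{X_y}$ is not invertible.

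2) Let $B\subset\pi$ be $K$-stable and let $\xi\in\overline V$ satisfy $B\otimes\xi\subset S$. If $y\in\Ch(B^\vee)$, then $\overline{X_y}\,\xi=0$.
\end{proposition}

\begin{proof}
Let $W$ be the lattice dual to $V^0$. Write the $\OO$-dual of $\Pi^0$ as $\mathscr F/N$. The $\OO$-dual of $\Pi'\cap(\Pi^0\otimes V^0)$ is then an $\OO$-flat quotient $(\mathscr F\otimes W)/N'$. We have $N\otimes W\subset N'$, and the reduction of this quotient is $S^\vee$.

For $x\in\mathscr F$ and $w\in W$,
$$b_a(x\otimes w)=b_ax\otimes w+g_ax\otimes b_aw,\qquad b_aw\in\varpi W.$$
So $\mathscr F\otimes W$ is free on the $e_j\otimes w_i$, for a basis $(w_i)$ of $W$. For $r$ close to $1$, its norm is the product norm and its graded module is $(\gr\mathscr F)\otimes\overline W$. The Lie algebra acts on $\mathscr F_r\otimes W$ by the Leibniz rule.

Let $c$ and $c'$ be the eigenvalues of $\cas$ on $\Pi^\an$ and $\Pi'^\an$. Take $x=e_j$ and $w=w_i$. The closure of $N'[1/p]$ contains
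\begin{equation}\label{rel}
(\cas-c')(x\otimes w)-\big((\cas-c)x\big)\otimes w
=2\sum_aX_ax\otimes X^aw+x\otimes(\cas+c-c')w .
\end{equation}
The last term is bounded independently of $r$.

Expand $X_a=\sum_{n\geq1}(-1)^{n-1}b_a^n/n$ in the sum. The term with $n=p^j$ has norm at most $Cp^tr^{\omega(t)}$, where $t=t_a+j$. The other terms with $v_p(n)=j$ satisfy a strictly smaller bound. By strict convexity of $\omega$, each $t\in e^{-1}\Z$ is the unique maximum point of $t'\mapsto p^{t'}r^{\omega(t')}$ for a suitable $r$. As $t\to\infty$, this $r$ tends to $1$ and the maximum tends to infinity. Put
$$\Theta_t=\sum_{a\,:\ t-t_a\in\Z}b_a^{\,p^{t-t_a}}\otimes\overline{X^a}\ \in\ A\otimes{\rm End}(\overline W).$$
For $t$ large, either $\Theta_t(\bar x\otimes\bar w)=0$, or this element is the symbol of (\ref{rel}) up to a unit of $k[\varepsilon^{\pm1}]$. Lemma \ref{grob} therefore gives
\begin{equation}\label{theta}
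\Theta_t\big(\gr\overline{\mathscr F}\otimes\overline W\big)\subset\gr\overline{N'}\qquad\text{for all large }t.
\end{equation}
By construction, the endomorphism $\overline{X_y}$ of $\overline W$ is a $\bar k$-linear combination of the $\Theta_t(y)$ with $t$ large.

If $y\in\Ch(S^\vee)$, then (\ref{theta}) shows that the images of the $\Theta_t(y)$ do not span $\overline W\otimes\bar k$. So $\overline{X_y}$ is not surjective on $\overline W$. Transposing gives 1).

In the situation of 2), consider the surjection $\overline{\mathscr F}\otimes\overline W\to B^\vee$ sending $x\otimes w$ to the image of $\langle w,\xi\rangle x$. It kills $\overline{N'}$. By (\ref{theta}), the polynomials $\langle\Theta_tw,\xi\rangle\in A$ kill $\gr B^\vee$, so they vanish at $y$. Hence $\langle\overline{X_y}w,\xi\rangle=0$ for all $w\in\overline W$.
\end{proof}

\section{Groups of rank at most one}

We will use the following lemma to change the group slightly.

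\begin{lemma}\label{cliff}
Let $H'\subset H$ be an open normal subgroup of finite index, and suppose that $\cas$ is $\Ad(H)$-invariant. Then, up to enlarging $L$, the group $H$ has an absolutely irreducible representation that is not scalar (resp.\ is transcendental) if and only if $H'$ has one.
\end{lemma}

\begin{proof}
Let $\sigma$ be an irreducible representation of $H$, and let $\sigma'\subset\sigma$ be irreducible under $H'$. Then $\sigma$ is a finite sum of conjugates of $\sigma'$, so $\sigma^\an$ and $\sigma'^\an$ have the same annihilator in $L[\cas]$. Given $\sigma$, take for $\sigma'$ an absolutely irreducible $H'$-subrepresentation. Given $\sigma'$, take for $\sigma$ an absolutely irreducible subrepresentation of $\Ind_{H'}^H\sigma'$. It contains a conjugate of $\sigma'$.
\end{proof}

\subsection{Division algebras}

\begin{proposition}\label{div}
Let $D$ be a central division algebra of degree $n\geq2$ over a finite extension $F$ of $\qp$. Then $D^*/F^*$ has an absolutely irreducible representation that is not scalar.
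\end{proposition}

\begin{proof}
By Lemma \ref{cliff}, we may replace $D^*/F^*$ by an open normal subgroup $H$ small enough to be identified with an open subgroup of ${\rm SL}_1(D)$.

Choose a closed subgroup $T=\exp(\zp X)\simeq\zp$ of $H$. The eigenvalues of $X$ on finite dimensional representations of $\hh$ form a countable set. So there is a character $\chi$ of $T$ whose derivative at $X$ lies outside this set. By Frobenius reciprocity, $\Ind_T^H\chi$ has no non-zero finite dimensional subrepresentation. It therefore contains an infinite dimensional absolutely irreducible $\Pi$. If $\Pi$ is not scalar we are done, so assume that it is.

Let $D$ act on $V=L^n$ through a splitting $D\otimes_FL\simeq M_n(L)$. Let $\varpi_D$ be a uniformiser of $D$, and choose $\lambda\in L$ with $|\lambda|^n=|{\rm Nrd}\,\varpi_D|$. The group generated by $\OO_D^*$ and $\lambda^{-1}\varpi_D$ is bounded, so it preserves a lattice $V^0$. Every element of $D^*$ is then a scalar multiple of an automorphism of $V^0$. Hence $\overline X$ is invertible for all $X\in\hh-\{0\}$.

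Let $\Pi'\subset\Pi\otimes V$ be absolutely irreducible, and suppose that it is scalar. Proposition \ref{key}, 1) gives $\Ch(S^\vee)\subset\{0\}$, so $\Pi'$ is finite dimensional. The image of $\Pi'\otimes V^*\to\Pi$ is then a non-zero finite dimensional subrepresentation of $\Pi$, a contradiction.
\end{proof}

\subsection{The quaternion algebra over $\qp$}

\begin{proof}[Proof of Theorem \ref{th2}, 1)]
Write $D=E\oplus E\varpi_D$, with $\varpi_D^2=p$. Then $\hh=\mathfrak t\oplus E\varpi_D$, where $\mathfrak t$ is the trace zero line of $E$. This sum is orthogonal, and on $E\varpi_D$ the invariant form is a multiple of the norm form of $E$.

Choose a $\zp$-basis $X_1,X_2$ of $\OO_E\varpi_D$ and a basis $X_3$ of $\mathfrak t$. Up to a non-zero factor,
$$\cas=q(X_1,X_2)+\kappa X_3^2+(\text{linear terms}),$$
where $q$ has coefficients in $\zp$ and its reduction $\bar q$ is anisotropic over $\fp$. Dividing $X_3$ by a power of $p$, we arrange that $\kappa\in p\zp$. Now rescale the whole basis and apply \S\ref{filt}, with all $\omega_a=1$.

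Let $\Pi'$ be a non-zero subrepresentation of the induced representation. Suppose that $P(\cas)$ kills $\Pi'^\an$, where $P$ is monic of degree $d$. Evaluation at $1$ is a non-zero vector $v\in\Pi'^*$ with $g_3v=\chi(g_3)^{-1}v$. Write $\Lambda v=\Lambda/N$. Since $\chi(g_3)\equiv1$ modulo $\varpi$, we have $b_3\in\gr\overline N$.

For $j$ large, define $r$ by $r^{p^j(p-1)}=|p|$. At this radius exactly two terms of $\log(1+b_a)$ have maximal norm. Up to a unit of $k[\varepsilon^{\pm1}]$ independent of $a$, the symbol of $X_a$ is
$$b_a^{p^j}+\eta\, b_a^{p^{j+1}},$$
where $\eta$ is $\pm1$ times the inverse of the symbol of $p$. Also $\|X_a\|_r\to\infty$ as $j\to\infty$. So, up to a unit, the symbol of $P(\cas)$ is
$$\bar q\big(b_1^{p^j}+\eta b_1^{p^{j+1}},\ b_2^{p^j}+\eta b_2^{p^{j+1}}\big)^d .$$
As $P(\cas)$ lies in the closure of $N[1/p]$, Lemma \ref{grob} shows that this symbol lies in $(\gr\overline N)[\varepsilon^{\pm1}]$.

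Let $y\in\Ch(\overline\Lambda/\overline N)$. Put $z=(y_1^{p^j},y_2^{p^j})$, and let $z'$ be its image under Frobenius. Specialising $\varepsilon$, we get $\bar q(z+\eta z')=0$ for all $\eta\in\bar k^*$. So $\bar q$ vanishes on the span of $z$ and $z'$, which is therefore not the whole plane. If $z\neq0$, the line $\bar kz$ is thus stable under Frobenius. It is then an isotropic line defined over $\fp$, which is impossible. Hence $y_1=y_2=0$, and we know that $y_3=0$.

It follows that $(\Lambda v)[1/p]$ is finite dimensional. But $X_3$ acts on $v$ by minus the derivative of $\chi$. This contradicts the hypothesis on $\chi$.
\end{proof}

\subsection{The group $\GL_2(\qp)$}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $D^\dagger\subset D_{\rm rig}$ be the $(\varphi,\Gamma)$-modules of $\rho$ over the bounded Robba field $\mathscr E^\dagger$ and over the Robba ring. Let $\nabla$ be the infinitesimal action of $\Gamma$, and put $t=\log(1+T)$. Let $\delta$ be the central character of $\Pi=\Pi(\rho)$, and put $M=\Pi^*\otimes\delta$ and $M^\an=(\Pi^\an)^*\otimes\delta$. We use the following facts.

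$\bullet$ There is an equivariant embedding $M^\an\subset D_{\rm rig}\boxtimes\mathbf P^1$, under which $M\subset D^\dagger\boxtimes\mathbf P^1$ (\cite[\S V.2]{C1} and \cite{CD}).

$\bullet$ Let $u^+,u^-,h$ be the standard basis of $\mathfrak{sl}_2$. After applying $\Res_{\zp}$, the element $u^+$ acts as $t$, and $h$ acts as $2\nabla$ plus a constant. The element $\cas=u^+u^-+u^-u^++h^2/2$ acts on $M^\an$ by $((a-b)^2-1)/2$ \cite{D1}.

$\bullet$ $\Pi$ has Gelfand--Kirillov dimension at most $1$ \cite{DPS2}.

Up to a twist, $M\otimes L^2$ is the dual of $\Pi\otimes L^2$. It also has dimension at most $1$. So in a descending chain of its submodules, the successive quotients are eventually finite dimensional (see \cite[\S3]{DPS2}). On $M^\an\otimes L^2$, the operator $\cas$ satisfies the quadratic equation with roots $((a-b\pm1)^2-1)/2$. Since $a-b\notin\Z$, neither root is an eigenvalue of $\cas$ on a finite dimensional representation. So these quotients vanish, and $\Pi\otimes L^2$ has finite length.

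Suppose that it has a non-zero scalar quotient. Then $\cas$ has an eigenvector
$$\mu=\mu_1\otimes w_1+\mu_2\otimes w_2\in M\otimes L^2,$$
where $w_1,w_2$ is the standard basis. Put $z_i=\Res_{\zp}\mu_i\in D^\dagger$. Translating $\mu$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ if necessary, we may assume that $(z_1,z_2)\neq(0,0)$.

The vector $\mu$ is also an eigenvector of $u^+\otimes u^-+u^-\otimes u^++\frac12h\otimes h$. The coefficient of $w_2$ in this eigenvalue equation gives
$$tz_1=(\nabla-c)z_2$$
for some $c\in L$. In particular $z_2\neq0$, so the set
$$D'=\{z\in D^\dagger\mid(\nabla-c)z\in tD^\dagger\}$$
is non-zero. It is an $\mathscr E^\dagger$-subspace, because $\nabla f=t(1+T)f'$ and $(1+T)f'\in\mathscr E^\dagger$ for $f\in\mathscr E^\dagger$. It is stable under $\varphi$ and $\Gamma$, which commute with $\nabla$ and preserve the line $Lt$. As $\rho$ is irreducible, $D'=D^\dagger$ by \cite{CC}.

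Therefore $(\nabla-c)D_{\rm rig}\subset tD_{\rm rig}$. The Sen operator of $\rho$ is induced by $\nabla$ modulo $t$, so it is scalar. This contradicts $a\neq b$.
\end{proof}

\subsection{The group $\PGL_2(F)$}

\begin{proposition}\label{pgl}
Let $F$ be a finite extension of $\qp$, with $F=\qp$ if $p=2$. Then $\PGL_2(F)$ has an absolutely irreducible representation that is not scalar.
\end{proposition}

\begin{proof}
First let $F=\qp$. Choose $\rho$ as in Theorem \ref{th3} with $\delta(-1)=-1$; for instance, induce a suitable character from the unramified quadratic extension. The central character of $\Pi(\rho)\otimes L^2$ is trivial on $-1$, so it is a square once $L$ is large. Twist by a character of the determinant to make it trivial, and take an absolutely irreducible quotient.

Now let $F\neq\qp$, with $p$ odd and uniformiser $\varpi_F$. Let $Z$ be the centre of $\GL_2(F)$ and let $K_0=\GL_2(\OO_F)$. By \cite{HKV}, there is an absolutely irreducible admissible supersingular representation $\kappa$ of $\PGL_2(F)$ over $k$. By \cite[\S6]{Pa2}, there is a unitary representation of $\GL_2(F)$, trivial on $\varpi_F$, whose reduction contains $\kappa$ and is an injective envelope of $\kappa$ as a $K_0$-representation.

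The dual of its unit ball is a projective $\OO[[K_0]]$-module surjecting onto $\kappa^\vee$. The $Z$-coinvariants of this module are non-zero and $\OO$-flat. So the representation has non-zero $Z$-invariants. Let $\Pi$ be an absolutely irreducible subrepresentation of these invariants, and let $\pi$ be the reduction of its unit ball $\Pi^0$. Then
\begin{equation}\label{soc}
\text{every irreducible $K_0$-subrepresentation of $\pi$ lies in $\kappa$.}
\end{equation}

Let $V=\mathfrak{sl}_2(F)\otimes_FL$ be the adjoint representation, for an embedding $F\to L$. Let $\Pi'\subset\Pi\otimes V$ be absolutely irreducible. We suppose that $\Pi$ and $\Pi'$ are both scalar, and derive a contradiction.

Each vertex $x$ of the tree defines a lattice $V_x\subset V$. Let $S_x\subset\pi\otimes\overline V_x$ be the reduction of $\Pi'\cap(\Pi^0\otimes V_x)$. If $x'$ is a neighbour of $x$, there is a standard basis $u^+,h,u^-$ such that
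$$V_x=\langle u^+,\,h,\,u^-\rangle,\qquad V_{x'}=\langle\varpi_F^{-1}u^+,\,h,\,\varpi_Fu^-\rangle.$$
Let $\ell_{xx'}\subset\overline V_x$ be the line spanned by $u^+$. Then $\ell_{x'x}\subset\overline V_{x'}$ is spanned by $\varpi_Fu^-$. Put
$$B_{xx'}=\{v\in\pi\mid v\otimes\ell_{xx'}\subset S_x\}.$$
We have $gB_{xx'}=B_{gx,gx'}$ for all $g\in\GL_2(F)$.

\begin{lemma}\label{forward}
The spaces $B_{xx'}$ are non-zero. If $x',x''$ are distinct neighbours of $x$, then $B_{xx''}\subset B_{x'x}$.
\end{lemma}

\begin{proof}
Let $\lambda_{xx'}$ be the coefficient of $u^-$, a linear form on $\overline V_x$. Multiplying an element of $\Pi'\cap(\Pi^0\otimes V_x)$ by $\varpi_F$ and reducing it at $x'$ shows that
$$(1\otimes\lambda_{xx'})(S_x)\subset B_{x'x}.$$
Up to a scalar, $\lambda_{xx'}$ is the pairing with $\ell_{xx'}$ under the trace form. So it does not vanish on $\ell_{xx''}$, which gives the inclusion. As $x'$ varies, these forms span the dual of $\overline V_x$. Since $S_x\neq0$, some $B_{x'x}$ is non-zero, and hence all are.
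\end{proof}

\begin{lemma}\label{inter}
The space $B_{xx'}\cap\sum_{x''\neq x'}B_{xx''}$ is finite dimensional.
\end{lemma}

\begin{proof}
Apply \S\ref{tens} with $V^0=V_x$, taking $K$ small enough to fix the neighbours of $x$. If the intersection is infinite dimensional, then $\Ch$ of its dual contains a point $y\neq0$. This point lies in $\Ch(B_{xx'}^\vee)$, and in $\Ch(B_{xx''}^\vee)$ for some $x''\neq x'$. By Proposition \ref{key}, 2), the operator $\overline{X_y}$ kills both $\ell_{xx'}$ and $\ell_{xx''}$.

As $p$ is odd, $\overline{X_y}$ is the adjoint action of a non-zero element of $\mathfrak{sl}_2(k)$. Such an element cannot commute with two non-proportional nilpotent elements.
\end{proof}

\begin{lemma}\label{weight}
There is an equivariant family of subspaces $\sigma_x\subset\kappa$, each irreducible under the stabiliser of the vertex $x$, such that $\sigma_x\subset B_{x'x}$ for every neighbour $x'$ of $x$.
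\end{lemma}

\begin{proof}
The argument is a variant of one in \cite{Pa1}. Let $I_1$ be the pro-$p$ Iwahori subgroup of an edge $(x',x)$. Consider the Hecke operator
$$U=\sum_n n\begin{pmatrix}\varpi_F&0\\0&1\end{pmatrix}$$
on $\pi^{I_1}$, in coordinates where its terms send $(x',x)$ to the edges $(x,x'')$ with $x''\neq x'$. By Lemma \ref{forward}, it preserves $B_{x'x}^{I_1}\neq0$.

The operator $U$ is nilpotent. Otherwise the ordinary part of $\pi$ would be non-zero. By \cite{Em}, $\pi$ would then contain a non-zero quotient of a principal series, after enlarging $k$. By (\ref{soc}) this quotient would contain the supersingular representation $\kappa$, which is impossible.

So $B_{x'x}$ contains an eigenvector $v$ of the Iwahori subgroup with $Uv=0$. The translates of $v$ give a line in each $B_{xx''}$, where $x''$ now runs over all neighbours of $x$. The stabiliser of $x$ permutes these lines transitively, and $Uv=0$ is a non-trivial linear relation among them. By transitivity, each line lies in the sum of the others. Lemma \ref{forward} then shows that the sum of all the lines lies in $B_{x'x}$, for every neighbour $x'$ of $x$.

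Take for $\sigma_x$ an irreducible subrepresentation of this sum, and translate it to the other vertices. It lies in $\kappa$ by (\ref{soc}).
\end{proof}

We return to the proposition. For an edge $(x,x')$, let $J_{x'}\subset\kappa$ be the sum of the $\sigma_z$ over the vertices $z$ on the side of $x'$. Define $J_x$ similarly. Lemmas \ref{forward} and \ref{weight} give
$$J_{x'}\subset B_{xx'},\qquad J_x\subset\sigma_x+\sum_{x''\neq x'}B_{xx''}.$$
By Lemma \ref{inter}, $J_x\cap J_{x'}$ is finite dimensional.

As in Hu's theory of canonical diagrams \cite{Hu}, this implies that $\kappa$ is finitely presented. Here is the argument. The compact induction $\bigoplus_z\sigma_z$ surjects onto $\kappa$; call the elements of the kernel relations. There is an integer $R$, independent of the edge, such that each element of $J_x\cap J_{x'}$ has a preimage supported on the side of $x'$, within distance $R$ of $x'$.

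Let $f$ be a relation supported in the ball of radius $n>R+1$ about an origin. Let $x'$ be a vertex at distance $n-R-1$ from the origin, and let $x$ be its predecessor. The part of $f$ on the side of $x'$ maps into $J_x\cap J_{x'}$. Replace it by a preimage as above. This changes $f$ by a relation supported in a ball of radius $R+1$. Doing so for every such $x'$ lowers the radius of the support of $f$. So the kernel is generated by the relations supported in one ball of radius $R+1$, and these form a finite dimensional space.

But for $F\neq\qp$, an irreducible supersingular representation of $\GL_2(F)$ with a central character is never finitely presented (\cite{Wu}; see \cite{Sc} for quadratic $F$). Hence $\Pi$ or $\Pi'$ is not scalar.
\end{proof}

\section{Parabolic induction}

In this section we write algebraic groups and their groups of $\qp$-points with the same letter.

\subsection{An irreducibility result}

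\begin{proposition}\label{ind}
Let $P=MN$ be a parabolic subgroup of $G$. Let $\sigma$ be an absolutely irreducible representation of $M$, trivial on the centre of $M$.

1) There is an unramified character $\chi$ of $M$ such that the continuous induction $I=\Ind_P^G(\sigma\otimes\chi)$ is absolutely irreducible.

2) If $P$ is minimal, we may choose $\chi$ unitary, after enlarging $L$. Then $I$ is unitary.
\end{proposition}

\begin{proof}
We may assume $P\neq G$. Let $\overline N$ be the opposite unipotent radical. Choose $z$ in the maximal split central torus of $M$ such that all eigenvalues of $\Ad(z)$ on ${\rm Lie}(\overline N)$ have absolute value $<1$. Choose a compact open subgroup $\overline N_0\subset\overline N$ with $z\overline N_0z^{-1}\subset\overline N_0$.

Let $I_0\simeq\mathscr C(\overline N_0,\sigma)$ be the space of functions in $I$ supported on $P\overline N_0$. Let $I_\infty$ be the space of those vanishing there, so that $I=I_0\oplus I_\infty$. For $v\in\sigma$, let $[v]\in I_0$ be the function equal to $v$ on $\overline N_0$. Define $\varphi f(g)=\chi(z)^{-1}f(gz)$. Then $\varphi f(\bar n)=f(z^{-1}\bar nz)$ for $\bar n\in\overline N$, and $\varphi$ is an isometry of $I_0$ into itself for the supremum norm.

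Let $\Pi'\subset I$ be a non-zero subrepresentation. It suffices to prove that
\begin{equation}\label{star}
[f(1)]\in\Pi'\qquad\text{for all }f\in\Pi'.
\end{equation}
Indeed, the values $f(1)$ form a non-zero $M$-stable subspace of $\sigma$, which is dense. So (\ref{star}) puts every $[v]$ in $\Pi'$. The $\overline N_0$-translates of the $\varphi^j[v]$ span a dense subspace of $I_0$, and the $G$-translates of $I_0$ span $I$. The arguments below remain valid, with the same $\chi$, over any finite extension of $L$.

\medskip
1) Let $e$ span the line $\bigwedge^{\dim N}{\rm Lie}(N)$ in $\bigwedge^{\dim N}{\rm Lie}(G)$, on which we let $G$ act on the right by $\Ad(g^{-1})$. The stabiliser of this line is $P$, which acts on it by a character $\lambda$. There is $c>1$ such that the other eigenvalues of $z$ have absolute value at least $c|\lambda(z)|$. Use the lattice norm given by an eigenbasis for $z$. For each compact set $\Omega\subset G-P$, there is then $c_\Omega>0$ with
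$$\|exz^j\|\geq c_\Omega\,c^j|\lambda(z)|^j\qquad(x\in\Omega,\ j\geq0).$$

Let $C$ be the operator norm of $z$ on $\Ind_P^G\sigma$, and choose an integer $\nu\geq1$ with $c^\nu>C$. Let $\chi:M\to p^{\Z}$ and $u:G\to p^\Z$ be defined by $|\chi|=|\lambda|^{-\nu}$ and $|u(g)|=\|eg\|^{-\nu}$. Multiplication by $u$ is an isomorphism of Banach spaces from $\Ind_P^G\sigma$ onto $I$. Therefore
$$\sup_{x\in\Omega}\|\varphi^jf(x)\|=O\big((C/c^\nu)^j\big)\qquad(f\in I).$$
So the $I_\infty$-component of $\varphi^jf$ tends to $0$. Taking $\Omega=\overline N_0-z\overline N_0z^{-1}$ shows that $f$ is bounded on $\overline N$. Hence $(\varphi^jf)_j$ is bounded, and $\varphi$ is power bounded.

Start from an $\overline N_0$-invariant norm on $I$ that restricts to the supremum norm on $I_0$, and replace it by $\sup_j\|\varphi^jf\|$. Its unit ball $I^0$ is stable under $\overline N_0$ and $\varphi$. It meets $I_0$ in $\mathscr C(\overline N_0,\sigma^0)$, where $\sigma^0$ is the unit ball of $\sigma$.

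Fix $n\geq1$ and put $Y=\sigma^0/\varpi^n$. Inside $I^0/\varpi^n$, let $\mathscr A$ be the intersection of $\mathscr C^\infty(\overline N_0,Y)$ with the image of $\Pi'\cap I^0$. It is stable under $\overline N_0$ and $\varphi$. Put $Y'=\{v\in Y\mid[v]\in\mathscr A\}$. Applying $\varphi$ and translations, we get $\mathscr C^\infty(\overline N_0,Y')\subset\mathscr A$.

This inclusion is an equality. Otherwise the image of $\mathscr A$ in $\mathscr C^\infty(\overline N_0,Y/Y')$ would contain a non-zero vector fixed by the pro-$p$ group $\overline N_0$. That vector is a constant function, contradicting the definition of $Y'$.

Now let $f\in\Pi'\cap I^0$. For $j$ large, the reduction of $\varphi^jf$ lies in $\mathscr A$, and its value at $1$ is the reduction of $f(1)$. So $[f(1)]\in\Pi'+\varpi^nI^0$. As $n$ is arbitrary, (\ref{star}) follows.

\medskip
2) Here $M$ is compact modulo its centre. So $\sigma$ has an $M$-stable unit ball $\sigma^0$, and $\sigma^0/\varpi^n$ is a union of subrepresentations of finite length. Enlarge $L$ so that the finitely many irreducible smooth $k$-representations of $M$ trivial on the centre are absolutely irreducible.

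For each simple root $\alpha$, let $M'_\alpha$ be the group generated by the root groups of $\pm\alpha$. Choose $z_\alpha\in M'_\alpha$, central in $M$ and lying in no compact subgroup. Choose an unramified $\chi:M\to\OO^*$ with $\chi(z_\alpha)\not\equiv1$ modulo $\varpi$ for all $\alpha$.

Let $\tau$ be an irreducible subquotient of $Y=(\sigma^0/\varpi^n)\otimes\chi$. It is non-trivial on $M\cap M'_\alpha$ for every $\alpha$. By \cite{AHHV}, the smooth induction $\Ind_P^G\tau$ is then irreducible.

We claim that every subrepresentation $\mathscr A\subset\Ind_P^GY$ is induced from a subrepresentation of $Y$. Let $Y'$ be the largest subrepresentation with $\Ind_P^GY'\subset\mathscr A$. If the image of $\mathscr A$ in $\Ind_P^G(Y/Y')$ is non-zero, it contains a subrepresentation isomorphic to some $\Ind_P^G\tau$. Parabolic induction is fully faithful \cite{Em}, so this embedding comes from an embedding $\tau\subset Y/Y'$. That contradicts the maximality of $Y'$.

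Apply the claim to the reduction of $\Pi'\cap I^0$, where $I^0$ is now the unit ball for the supremum norm on $G$. We obtain $[f(1)]\in\Pi'+\varpi^nI^0$ for all $f\in\Pi'\cap I^0$ and all $n$. This gives (\ref{star}).
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{th1} and of Theorem \ref{th2}, 2)]
We choose a Levi subgroup $M$ and a simple factor $H$ of $M^{\rm ad}$. If $G$ is not quasi-split, take $M$ minimal. It is not a torus, and each $H$ is anisotropic, so it has the form $\Res_{F/\qp}\PGL_1(D)$ with $D\neq F$ a division algebra. For Theorem \ref{th2}, take the quaternionic factor. In case b) of Theorem \ref{th1}, take $M$ and $H$ as in the statement.

The Lie algebra $\hh$ is an ideal of ${\rm Lie}(M)$. The invariant form of ${\rm Lie}(G)$ restricts to a non-degenerate form on it. We write $\cas_G$ and $\cas_H$ for the two Casimir elements.

By Propositions \ref{div} and \ref{pgl}, $H$ has an absolutely irreducible representation that is not scalar. In the quaternionic case, Theorem \ref{th2}, 1) provides a transcendental one. The image of $M$ in $H$ is an open normal subgroup of finite index. By Lemma \ref{cliff} and inflation, we obtain an absolutely irreducible representation $\sigma$ of $M$, factoring through this image, on which $\cas_H$ has the same property. It is trivial on the centre of $M$.

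Let $I=\Ind_P^G(\sigma\otimes\chi)$ be as in Proposition \ref{ind}. It is absolutely irreducible, and we take it unitary when $G$ is not quasi-split. Evaluation at $1$ gives a map $I^\an\to\sigma^\an$. It is surjective, because $[v]$ is locally analytic for $v\in\sigma^\an$. It is equivariant for ${\rm Lie}(M)$, as $\chi$ is smooth, and it kills ${\rm Lie}(N)\cdot I^\an$.

Modulo ${\rm Lie}(N)\,U({\rm Lie}(G))$, the element $\cas_G$ is the sum of the Casimir element of $M$ and an element of the centre of ${\rm Lie}(M)$. This sum acts on $\sigma^\an$ as $\cas_H$. So evaluation at $1$ intertwines $\cas_G$ with $\cas_H$, and any polynomial equation satisfied by $\cas_G$ on $I^\an$ is satisfied by $\cas_H$ on $\sigma^\an$. Hence $I$ is not scalar, and it is transcendental in the quaternionic case.

Finally, if $I^\an$ had finite length, then $\cas_G$ would be algebraic on each of its irreducible constituents by \cite{DS}, and hence on $I^\an$. So $I^\an$ has infinite length when $I$ is transcendental.
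\end{proof}

\begin{remark}
Our arguments do not settle the conjecture for groups built from the quasi-split ${\rm SU}_3$, nor, when $p=2$, for the quasi-split groups not covered by b). For quasi-split groups we make no claim about unitary representations. On the examples given by Theorem \ref{th3}, the Casimir operator satisfies a quadratic equation. We do not know whether $\GL_2(\qp)$ has an irreducible transcendental representation.
\end{remark}

\end{document}
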